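\documentclass[10pt]{article}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Gcal}{\mathcal G}\newcommand{\Lcal}{\mathcal L}\newcommand{\Ocal}{\mathcal O}
\newcommand{\ga}{\mathfrak a}\newcommand{\gq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
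\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Gal}{Gal}

\title{\Huge Congruences with CM elliptic curves and Serre's uniformity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Frey--Mazur conjecture over $\Q$ when one of the two elliptic curves has complex multiplication. We also prove that the mod $p$ representation of a non-CM elliptic curve over $\Q$ is surjective once $p$ exceeds a bound which is polynomial in the product of the primes of additive reduction, regardless of the multiplicative ones. Both results follow from a theorem on points of nonsplit Cartan modular curves over a quadratic field. In place of a rank zero quotient, we use the rank one factors of the jacobian of $X(p)$. A first moment of central derivatives of $L$-functions shows that a non-CM point would correlate with a Heegner point for the N\'eron--Tate pairing, and an inequality of Vojta type on $X(p)\times X(p)$, uniform in $p$, forbids this.
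\smallskip

\textbf{MSC2020}\quad 11G05, 11G18, 11F67 and 14G40.
\end{abstract}

\section{Introduction}

For an elliptic curve $E$ over a number field $K$ and a prime $p$, let $\rho_{E,p}:\Gal(\overline K/K)\to\GL_2(\F_p)$ be the representation on $E[p]$. Our goal is the following theorem.

\begin{thm}\label{thmmain}
There is an absolute constant $c$ with the following property. Let $K$ be a quadratic field of discriminant $D$, and $E$ an elliptic curve over $K$ without complex multiplication. If the image of $\rho_{E,p}$ lies in a nonsplit Cartan subgroup, then $p\le |D|^c$.
\end{thm}

\begin{rem}\hspace*{\fill}

$(a)$ The difficulty lies in the nine imaginary fields of class number one. For them, CM curves provide points on the modular curve for every large inert $p$, and all the relevant functional equations have sign $-1$.

$(b)$ We use Siegel's theorem on $L(1,\chi)$, so $c$ is not effective.
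\end{rem}

The Diophantine part of the proof is an inequality which holds for algebraic points of any degree. In its statement, $X$ is the modular curve of full projective level $p$, $m=|\PSL_2(\F_p)|$, $\T$ is the real Hecke algebra with its trace form $(\cdot,\cdot)$, and $h$ is the height of the $j$-invariant (see section \ref{secnot}).

\begin{prop}[Inequality of Vojta type]\label{propvojta}
Fix $0<\eps<1/10$ and $B\ge0$, and let $p$ be large in terms of them. Let $x,y\in X(\Qb)$ be noncuspidal points whose elliptic curves are not isogenous, with $j(x)\ne0,1728$, $h(x)\ge p^\eps$ and $h(y)\le B$. Let $s\in\T$ and $A\ge0$ satisfy $|(s,T)|\le A\deg T$ for every Hecke correspondence $T$ of degree at most $m$. If the N\'eron--Tate pairing $\theta=\la sx,y\ra$ is positive, then
\[
m^2\theta^3\ll_{\eps,B} p^{3\eps}\,h(x)\,|s|^2\left(A+p^{1/3}|s|+\frac{p^{2/3}|s|^2h(x)}{m\theta}\right).
\]
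\end{prop}

Theorem \ref{thmmain} has three consequences over $\Q$.

\begin{cor}\label{cormain}
There are absolute constants $c'$ and $p_0$ such that the following holds for every elliptic curve $E$ over $\Q$.

$(a)$ If $E$ has no CM and $N_{\rm add}$ is the product of its primes of additive reduction, then $\rho_{E,p}$ is surjective for all $p>(2N_{\rm add})^{c'}$.

$(b)$ If $E$ has no CM and $\rho_{E,p}$ arises from a newform with CM by a field of discriminant $D$, then $p\le|D|^{c'}$.

$(c)$ If $E_0/\Q$ has CM, $p>p_0$ and $E[p]\cong E_0[p]$ as Galois modules, then $E$ and $E_0$ are isogenous over $\Q$.
\end{cor}

\begin{rem}\hspace*{\fill}

$(a)$ Serre \cite{Se72} asked whether $(a)$ holds with an absolute bound. After \cite{Ma,Se81,BP}, the only remaining case is the normaliser of a nonsplit Cartan subgroup. We do not answer the whole question. We show that in a sequence of counterexamples, the quadratic field cut out by the normaliser must have discriminant at least a fixed power of $p$. The earlier general bounds involve all the bad primes \cite{Kr,Co} or the height of $E$ \cite{LF1}, and the case $N_{\rm add}=1$ is due to Mazur \cite{Ma}.

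$(b)$ The nonsplit case has been treated in the presence of an auxiliary isogeny, by Darmon and Merel \cite{DM} and Lemos \cite{Le}, and for $\Q$-curves by Ellenberg \cite{El} and Le Fourn \cite{LF1}. The isogeny serves to produce a quotient of rank zero. Le Fourn's paper \cite{LF2}, which is our starting point, obtains such quotients from a first moment of central values and explains the signs that limit the method. Rank one quotients are used for quadratic Chabauty in \cite{DLF}, and the $L$-functions of twists of $X(p)$ are studied in \cite{St}.

$(c)$ The Frey--Mazur conjecture predicts $(c)$ for every $E_0$. Its analogue over complex function fields is proved in \cite{BT}. For $E_0$ with CM, the primes which split in the CM field were known (see \cite{HK,BP}). We know of no proof in the literature covering all large $p$, even for a single $E_0$.

$(d)$ Turcas \cite{Tu} deduces Serre's uniformity from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu} that on 7 December 2026 Alp\"oge announced Vojta's conjecture and Serre's uniformity, with an archive that gives the statements and omits the proofs. The announced statements would imply Theorem \ref{thmmain} and Corollary \ref{cormain}. To our knowledge their proofs are not available, and nothing below depends on them.

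$(e)$ The line bundles in Proposition \ref{propvojta} are those of Mumford \cite{Mu} and Vojta \cite{Vo}, with a Hecke operator in place of the identity. The use of a known small point as an anchor, and of a finite group to multiply the gain, goes back to Bombieri's work on the Thue--Siegel principle \cite{Bo}.
\end{rem}

Section \ref{secnot} fixes the notations, and section \ref{seclocal} estimates N\'eron--Tate heights uniformly in $p$. Section \ref{seckey} shows that correspondences of small degree are modular, which gives the zero estimate for the proof of Proposition \ref{propvojta} in section \ref{secvojta}. The first moment is computed in section \ref{secmoment}, and the proofs are completed in section \ref{secfinal}.

\section{Notations}\label{secnot}

The prime $p$ is always large. Implied constants depend at most on $\eps$ (and on $B$ in section \ref{secvojta}). Outside section \ref{secvojta}, $\eps>0$ is arbitrarily small and may change from line to line. Heights and arithmetic intersection numbers are absolute, and sums over places $v$ carry the usual weights.

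\begin{itemize}
\item $X$ is the compactified modular curve over $\Q$ of elliptic curves with a basis of the $p$-torsion up to scalars. Its level group is $U=\widehat\Z^\times\ker(\GL_2(\widehat\Z)\to\GL_2(\F_p))$. The group $G=\PGL_2(\F_p)$ acts on $X$, with quotient the $j$-line. There are two geometric components, which are Galois conjugate. Each is a copy of $X(p)$, of genus $g\sim m/12$, with stabiliser $G^0=\PSL_2(\F_p)$ of order $m\sim p^3/2$. We write $h(x)$ for the Weil height of $j(x)$.

\item $J$ is the jacobian of $X$. A point $x$ is identified with the class in $J(\Qb)\otimes\R$ of $x$ minus a cusp of its component. By Manin--Drinfeld, the choice of cusp is irrelevant. Divisors invariant under $G^0$ have class zero. The N\'eron--Tate pairing $\la\cdot,\cdot\ra$ is minus the Arakelov pairing in degree zero, and is extended to a hermitian form on $J(\Qb)\otimes\C$.

\item On $\End(J_{\Qb})\otimes\R$, with Rosati involution $\dagger$, put $(s,t)=\Tr(st^\dagger\,|\,H_1(X(\C),\R))$ and $|s|^2=(s,s)$. The operator norm is $\|s\|$.

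\item We have $H^0(X_\C,\Omega^1)=\bigoplus_\pi\pi^U$. Here $\pi$ runs through the cuspidal representations of weight 2 and trivial central character which are unramified outside $p$ and of depth zero at $p$. Their conductor is $p$ or $p^2$. Each $\pi^U$ is an irreducible representation of $G$, of dimension $d_\pi\in\{p-1,p,p+1\}$. Let $e_\pi$ be the projector on it, and $\T=\bigoplus_\pi\R e_\pi$. This algebra is spanned by the $T_n$, $p\nmid n$, which act on $\pi^U$ by $\sqrt n\,\lambda_\pi(n)$. We put $W_\pi=L^{(p)}(1,\ad\pi)$, where a superscript removes Euler factors. By \cite{HL}, $p^{-\eps}\ll W_\pi\ll p^\eps$. If $\pi$ has CM, then $p\equiv3\bmod4$ and its field is $\Q(\sqrt{-p})$. The number of such $\pi$ is $O(p^{1/2+\eps})$, by the class number bound.

\item A \emph{Hecke correspondence} $T\subset X\times X$ is the one attached to a double coset of $U$. It consists of two Galois conjugate irreducible curves, called \emph{Hecke curves}. Each has degree $\deg T$ over both factors. The Hecke curves are exactly the components of the preimages of the modular curves $\Phi_N(j,j')=0$. Let $T^\natural$ be the average of the $G$-conjugates of $T$ and of its transpose. By Schur's lemma $T^\natural\in\T$, and $(s,T)=(s,T^\natural)$ for $s\in\T$. By Galois conjugation, $(s,Z)=(s,T)/2$ for each of the two curves $Z$ in $T$. A combination of Hecke correspondences with nonnegative real coefficients is called \emph{effective}, and $\deg$ is extended linearly.

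\item We use adelic line bundles in the sense of \cite{Zh}, written additively. Let $\bar F=\frac1mj^*\Ocal(1)$, with the Weil metrics. It is nef, of degree 1 on each component, with height $h/m$ and $\bar F^2=0$. For an endomorphism $s$, let $[s]$ be the pullback of the canonically metrised Poincar\'e bundle to $X\times X$ whose height at $(x,y)$ is $\la sx,y\ra$.

Let $X_1,X_2$ be geometric components, possibly equal, and let $F_1,F_2$ be the pullbacks of $F$ to $X_1\times X_2$. A curve $Z\subset X_1\times X_2$ of degrees $d_1,d_2$ over $X_1,X_2$ defines an endomorphism of $J$, and
\begin{equation}\label{eqinter}
Z\equiv d_2F_1+d_1F_2-[Z],\qquad Z\cdot[s]=(s,Z),\qquad Z\cdot Z'=d_1d_2'+d_2d_1'-(Z,Z').
\end{equation}
For Hecke curves, which preserve cusps, the first relation holds in $\operatorname{Pic}\otimes\Q$.
\end{itemize}

\section{Uniform estimates for N\'eron--Tate heights}\label{seclocal}

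We use a standard consequence of Raynaud's uniformisation (see \cite{Gu} for the description of the metrics).

\smallskip
$(\ast)$ \emph{At a finite place, the pullback of a canonically metrised line bundle on an abelian variety by an analytic map from an open polydisc has a frame of constant norm.}
\smallskip

\noindent Indeed, after a translation the image lies in one formal fibre of the semiabelian model.

\begin{lem}\label{lemdisc}
Let $x\in X(\Qb)$ be noncuspidal, with Legendre parameter $\lambda_0$. Deforming the level structure along the Legendre family makes $\lambda-\lambda_0$ a local parameter at $x$. Put $R_v=\min(|\lambda_0|_v,|\lambda_0-1|_v)$.

For $v$ finite, the parametrisation $\lambda\mapsto x(\lambda)$ converges on the open disc of radius $r_v=|2p|_v^{c_0}R_v$, with $c_0$ absolute, and $\log^+|j|_v$ is constant there. For $v$ infinite, it converges on the disc of radius $R_v$, and $\log^+|j|_v$ varies by $O(1)$ on the disc of radius $r_v=R_v/m$. Moreover,
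\[
\textstyle\sum_v\log(1/r_v)\ll h(x)+\log p .
\]
\end{lem}

\begin{proof}
The archimedean convergence holds because the disc avoids $0$ and $1$. The claims on $j$ and on $\sum_v\log(1/r_v)$ follow from $j=256(\lambda^2-\lambda+1)^3/\lambda^2(\lambda-1)^2$.

Let $v$ be finite. If $|j(x)|_v>1$, the Tate parameter satisfies $|q(\lambda)/q(\lambda_0)-1|_v<|p|_v^2$ on the disc, so it has an analytic $p$-th root there. Otherwise, after a change of variables which is needed only for $v|2$ and has bounded denominators, the family has a good Weierstrass equation, constant modulo $p^2\mathfrak m_v$. A $p$-torsion point at $\lambda_0$ lifts to a section $z$ such that $[p]z$ has formal parameter in $p^2\mathfrak m_v$. By the formal logarithm, $[p]z=[p]z'$ with $z'$ of parameter in $p\,\mathfrak m_v$ and vanishing at $\lambda_0$. Then $z-z'$ is the required torsion section.
\end{proof}

Fix a component of $X$, and let $\mu_{F,v}$ be the curvature measure of $\bar F$. Let $\Gcal_v(x,y)$ be the symmetric Green function for $\mu_{F,v}$, with singularity $-\log|x-y|_v$ and integral zero against $\mu_{F,v}$. By uniqueness,
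\begin{equation}\label{eqsumG}
\sum_{\gamma\in G^0}\Gcal_v(x,\gamma y)=\ell_v(j(x),j(y)),\qquad \ell_v(w,z)=\log^+|w|_v+\log^+|z|_v-\log|w-z|_v .
\end{equation}

\begin{lem}\label{lemgreen}
We have $\Gcal_v\ge0$ for $v\nmid p\infty$, and $\Gcal_v\ge-O(\log p/m)$ for $v\mid p\infty$.
\end{lem}

\begin{proof}
For $v\nmid p\infty$, $\Gcal_v$ is an intersection multiplicity on the smooth model. In general $\Gcal_v(x,\cdot)$ is superharmonic off the support of $\mu_{F,v}$. By the minimum principle and symmetry, we may therefore assume that both variables lie in this support.

Let $v$ be infinite, so that $|j(x)|=|j(y)|=1$. The Green function of the hyperbolic probability measure is $2\pi\int_0^\infty(k_t(x,y)-\frac3{\pi m})\,dt$, where $k_t\ge0$ is the heat kernel of $\Gamma(p)$. Comparison with $\SL_2(\Z)$ gives $k_1(x,x),k_1(y,y)\ll1$. By Selberg's bound, $|k_t(x,y)-\frac3{\pi m}|\ll e^{-3t/16}$ for $t\ge1$. Splitting the integral at $t=6\log m$ bounds it below by $-O(\log p/m)$. The correction needed to pass to $\mu_{F,v}$ is $1/m$ times the same correction in level one, so it is $O(1/m)$ at our points.

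Let $v|p$. By \cite[13.7.6]{KM}, $\mu_{F,v}$ is uniform on the $p+1$ Berkovich points $\zeta_0,\dots,\zeta_p$ given by the Igusa curves, which $G^0$ permutes doubly transitively. Let $D_i$ be the sum of the $(p-1)/2$ cusps whose Tate disc has boundary $\zeta_i$, with $\infty$ in $D_0$. The unit $\Delta(pz)/\Delta(z)$ has divisor $(p^2-1)D_0-(p-1)\sum_iD_i$. Its absolute value is $1$ at $\zeta_0$ and $p^{12}$ at the other $\zeta_i$. Hence, for $i\neq0$,
\[
\Gcal_v(\zeta_0,\zeta_0)-\Gcal_v(\zeta_i,\zeta_0)=\frac{24\log p}{(p^2-1)(p-1)} .
\]
Since $\sum_i\Gcal_v(\zeta_i,\zeta_0)=0$, the bound follows.
\end{proof}

For a symmetric $T\in\End(J_{\Qb})\otimes\R$, restrict $[T]$ to the diagonal of our component. Let $n_T$ be the degree of this restriction, $\mu_{T,v}$ its curvature, and $n_TF+D_T$ its class in $\operatorname{Pic}\otimes\R$.

\begin{lem}\label{lemheights}
For algebraic points $x,y$ of $X$:

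$(a)$ If $x\ne y$, then $\la x,y\ra\le(h(x)+h(y)+O(\log p))/m$.

$(b)$ For every $\pi$, $\la e_\pi x,x\ra\le d_\pi(h(x)+O(p^\eps))/m$. In particular, $\la sx,sx\ra\ll|s|^2(h(x)+p^\eps)/m$ for $s\in\T$, and $\la x,x\ra\ll h(x)+p^\eps$.

$(c)$ For $T$ symmetric, $\la Tx,x\ra=n_Th(x)/m-\la D_T,x\ra+O(p^\eps\|T\|)$.
\end{lem}

\begin{proof}
$(a)$ The pairing is zero if the components differ. Otherwise, equip $x$ and $y$ with the Green functions $\Gcal_v$. Then $x-\bar F$ and $y-\bar F$ are flat of degree zero, and their intersection gives $\la x,y\ra=(h(x)+h(y))/m-\sum_v\Gcal_v(x,y)$. Apply Lemma \ref{lemgreen}.

For the other parts, put $\Phi_T(x)=\sum_v\int\Gcal_v(x,y)\,d\mu_{T,v}(y)$. Adding these potentials to the metric turns its curvature into $n_T\mu_{F,v}$. Evaluating at a cusp $\infty$ to fix the constant, we obtain
\begin{equation}\label{eqexact}
\la Tx,x\ra=n_Th(x)/m-\la D_T,x\ra-\Phi_T(x)+\Phi_T(\infty).
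\end{equation}
By good reduction, only the places $v\mid p\infty$ contribute to $\Phi_T$.

$(b)$ For $T=e_\pi$ everything is $G^0$-invariant, so $D_T=0$ and $n_T=d_\pi$. Let $\nu_v$ be the probability measure $j_*\mu_{T,v}/d_\pi$. By \eqref{eqsumG}, $\Phi_T(x)=\frac{d_\pi}m\sum_v\int\ell_v(j(x),z)\,d\nu_v(z)$. We have $\ell_v\ge0$ at finite places, $\ell_v\ge-\log2$ at infinite places, and $\ell_v(\infty,z)=\log^+|z|_v$. At finite places $\nu_v$ is supported in $|z|_v\le1$, by $(\ast)$ applied to the Tate discs. It remains to prove that at an infinite place
\begin{equation}\label{eqcuspmass}
\textstyle\int\log^+|z|\,d\nu_v(z)\ll p^\eps .
\end{equation}
On the upper half-plane, with coordinate $\xi+i\eta$, we have $\nu_v=\varrho\,d\xi\,d\eta$. Here $\varrho$ is proportional to $\sum|\phi|^2$ over an orthonormal basis of $\pi^U$, and $\eta^2\varrho$ is $\SL_2(\Z)$-invariant. Write $\int_0^1\varrho\,d\xi=\sum_{n\ge1}b_ne^{-4\pi n\eta/p}$, with $b_n\ge0$.

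For $p\nmid n$, the $n$-th coefficient of $\phi$ is the first coefficient of a $G$-translate of $T_n\phi$. Therefore $b_n=n\lambda_\pi(n)^2b_1$. As $\eta\to0$, $\eta^2\int_0^1\varrho\,d\xi$ tends to $3/\pi$ by equidistribution of horocycles. By Rankin--Selberg, the terms with $p\nmid n$ alone contribute $\asymp p^2W_\pi b_1$ to this limit. So $b_1\ll p^{-2+\eps}$.

The integral \eqref{eqcuspmass} is $\ll1+\sum_nb_n\int_1^\infty\eta\, e^{-4\pi n\eta/p}d\eta$. The terms $n<p$ give $\ll p^2b_1\sum_{n<p}\lambda_\pi(n)^2/n\ll p^\eps$. The terms $n\ge p$ give at most twice the total mass of $\nu_v$.

$(c)$ As $\|T\|\pm T$ is positive semidefinite, $|\mu_{T,v}|\le\|T\|\mu_{1,v}$. The measure $\mu_{1,v}$ has mass $2g\le m$. Let now $\nu_v=j_*\mu_{1,v}/2g$. By Lemma \ref{lemgreen} and \eqref{eqsumG}, for $v\mid p\infty$,
\[
\textstyle\int|\Gcal_v(x,y)|\,d\mu_{1,v}(y)\ll\log p+\sup_w\left|\int\ell_v(w,z)\,d\nu_v(z)\right| .
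\]
For $v|p$, Lemma \ref{lemdisc} and $(\ast)$ show that $\nu_v$ is carried by points of the unit disc of radius at least $|p|_v^{6c_0}$. On these, $\ell_v\ll\log p$.

For $v$ infinite, the mean value inequality gives $\nu_v\ll d\xi\,d\eta$ on the standard fundamental domain. So $\nu_v\{|z-w|\le r\max(1,|w|)\}\ll r^{2/3}$ for $r\le1/2$. Together with \eqref{eqcuspmass}, averaged over $\pi$, this bounds the supremum by $O(p^\eps)$. We conclude by \eqref{eqexact}.
\end{proof}

\section{A key lemma on correspondences of small degree}\label{seckey}

The idea that commuting with a Hecke correspondence forces modularity is due to Clozel and Ullmo \cite{CU}.

\begin{lem}\label{lemkey}
An irreducible curve $Z\subset X_1\times X_2$ over $\Qb$ with $1\le d_1,d_2\le mp^{-2/3}$ is a Hecke curve.
\end{lem}

\begin{proof}
By Vinogradov's bound, there is a prime $q\le p^{0.31}$ which is not a square modulo $p$. Put $T=T_q\circ T_q$. It preserves each component.

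We claim that $T$ is central in $\End(J_{\Qb})$. Suppose there is a nonzero map between the $\ell$-adic representations of $\pi$ and $\pi'$ (take $\ell=p$), equivariant for an open subgroup of Galois. Then both have CM or neither has. In the first case $q$ is inert in $\Q(\sqrt{-p})$, and $T_q$ kills both. In the second case both representations are irreducible on open subgroups and have the same determinant. They therefore differ by a character of order at most 2, and $\lambda_\pi(q)^2=\lambda_{\pi'}(q)^2$. This proves the claim.

For $x,x'\in X_1$, the effective divisors $ZT(x)+TZ(x')$ and $TZ(x)+ZT(x')$ are thus linearly equivalent. Their degree $2(q+1)^2d_1$ is $o(m)$, while the gonality of $X(p)$ is at least $7m/800$ by \cite{Ab}. So they are equal, and $ZT(x)-TZ(x)$ does not depend on $x$. Taking $x$ generic shows that it is zero.

Choose an algebraic point $x$ such that neither $x$ nor $Z(x)$ contains a cusp. For each of the infinitely many $x'\in\bigcup_nT^n(x)$, every point of $Z(x')$ is isogenous to a point of $Z(x)$. The image of $Z$ in the $(j,j')$-plane therefore has infinitely many points in a product of two isogeny classes. By Habegger and Pila \cite[Theorem 3]{HP} (see also \cite{Or}), such a curve is horizontal, vertical or modular. As $d_1,d_2\ge1$, it is modular.
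\end{proof}

\section{The inequality on the product of two modular curves}\label{secvojta}

Let $Y=X_1\times X_2$, over a number field. The \emph{height} of a nonzero section $\sigma$ of an adelic line bundle is $\sum_v\log\|\sigma\|_{v,\sup}$. The next lemma plays the role of Siegel's lemma. It requires no positivity of the metrics in the direction of $X_1$.

\begin{lem}\label{lemsiegel}
Let $\bar L=\bar N-\bar M$, where $\bar N$ is a nef adelic $\Q$-line bundle on $Y$, and $\bar M$ is the pullback of a nef one $\bar M_0$ of positive degree on $X_1$. Assume that $L$ is nef and big. Let $\mu,\theta',V\ge0$ be such that, for $n$ sufficiently divisible:

$(i)$ every nonzero section of $nL$ has height at least $-\mu n$;

$(ii)$ those of height at most $\theta'n$ span a space of dimension at most $(L^2-V)n^2/2+o(n^2)$.

\noindent Then $\bar L^3\le3\mu L^2-3\theta'V$.
\end{lem}

\begin{proof}
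For a constant $k$, write $\bar L+k$ for the archimedean rescaling which adds $k$ to heights of points. We first show that for $k$ large
\begin{equation}\label{eqvol}
\widehat\vol(\bar L+k)\ge(\bar L+k)^3=\bar L^3+3kL^2 .
\end{equation}
By uniform approximation, we may assume that $\bar N$ and $\bar M_0$ come from nef hermitian models. Put $\bar L_\tau=\bar N+k-\tau\bar M$ for $0\le\tau\le1$. Take $k$ so large that $\bar L_1$, hence every $\bar L_\tau$, is big, and that $k\deg M_0\ge\bar M_0^2$.

By Chen's differentiability theorem \cite[Theorem 1.1]{Ch}, $\frac d{d\tau}\widehat\vol(\bar L_\tau)=-3\sup\bar S^2\bar M$. The supremum is over nef $\bar S$ on birational models such that $\bar R=\bar L_\tau-\bar S$ is effective. For such $\bar S$,
\[
\bar L_\tau^2\bar M-\bar S^2\bar M=\bar R\,(\bar S+\bar N)\,\bar M+(R\cdot F_1)(k\deg M_0-\tau\bar M_0^2)\ge0 ,
\]
where the last term comes from the projection formula. So $\widehat\vol(\bar L_\tau)-\bar L_\tau^3$ is nondecreasing. It vanishes at $\tau=0$ because $\bar L_0$ is nef. This proves \eqref{eqvol}.

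By \cite[Theorem 2.8 and Corollary 1.13]{BC}, $\widehat\vol(\bar L+k)=3\int_0^\infty\vol(L^{\ge\tau})\,d\tau$. Here $L^{\ge\tau}$ is the graded series spanned in degree $n$ by the integral sections of $n(\bar L+k)$ of norm at most $e^{-\tau n}$. The integrand is always at most $L^2$. It is at most $L^2-V$ for $\tau\ge k-\theta'$, and zero for $\tau>k+\mu$. Hence $\widehat\vol(\bar L+k)\le3(k+\mu)L^2-3\theta'V$, and we compare with \eqref{eqvol}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propvojta}]
Write $h=h(x)$, and let $Y$ be the component containing $(x,y)$. By Lemma \ref{lemheights} $(b)$ and Cauchy--Schwarz,
\begin{equation}\label{eqCS}
\theta^2\ll p^\eps|s|^2h/m .
\end{equation}
Put
\[
a=64\Big(A+p^{1/3}|s|+\frac{p^{2/3}|s|^2h}{m\theta}\Big),\qquad b=\min\Big(a,\frac{m\theta}{4h}\Big),\qquad I_1=\frac\theta{p^\eps h},\qquad I_2=\frac\theta{p^\eps}.
\]
We must prove $m^2\theta^3\ll p^{3\eps}h|s|^2a$. If $a\ge c_1m\theta$, for a small constant $c_1=c_1(B)$, this follows from \eqref{eqCS}. So assume $a\le c_1m\theta$. After a small perturbation, $s$ is a rational Hecke operator and $a,b,I_1,I_2$ are rational. By \eqref{eqCS},
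\begin{equation}\label{eqparams}
a\ge b,\qquad ab\ge8p^{2/3}|s|^2,\qquad mI_1I_2\le|s|^2,\qquad a\ge I_2,\qquad b\ge3I_1 .
\end{equation}
We consider on $Y$ the two $G^0$-invariant adelic line bundles
\[
\bar L_\pm=b\bar F_1+a\bar F_2\mp[s].
\]

\emph{Step 1: the zero estimate.} Let $O$ be the $G^0$-orbit of $(x,y)$. It has $m$ points, with at most one on each fibre over $X_1$ and at most three on each fibre over $X_2$. Take local parameters $z_1,z_2$ on the two factors at a point of $O$. The \emph{index} of a function there is the least value of $i_1/I_1+i_2/I_2$ over its monomials $z_1^{i_1}z_2^{i_2}$.

On the corresponding weighted blow-up of $O$, normalise the exceptional divisors $E_o$ so that the index is the multiplicity along $E_o$. Then $E_o^2=-I_1I_2$. We claim that $L_\pm-\sum_oE_o$ is nef. This means that every irreducible curve $Z\subset Y$, with indices $\iota_o$, satisfies
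\begin{equation}\label{eqnef}
|(s,Z)|+I_1I_2\sum_{o\in O}\iota_o\le bd_1+ad_2 .
\end{equation}
For fibres this follows from $a\ge I_2$ and $b\ge3I_1$. A Hecke curve misses $O$, since $x$ and $y$ are not isogenous. If its degree is at most $m$, \eqref{eqnef} follows from $a\ge A$. By Lemma \ref{lemkey}, we may now assume $d:=\max(d_1,d_2)>mp^{-2/3}$.

If $f$ is a local equation of $Z$, then $\partial f/\partial z_2$ defines a nonzero section of $\Ocal(Z)\otimes\Omega^1_{X_2}$ on $Z$. This bundle has degree $Z^2+(2g-2)d_2$. At $o$, the derivative has index at least $\iota_o-1/I_2$, so it meets $Z$ with multiplicity at least $I_1I_2\iota_o^2-I_1\iota_o$. Also $I_1\iota_o$ is at most the order of $f(z_1,0)$, which is at most $d_2$. Summing over $O$ and using \eqref{eqinter},
\[
|Z|^2+I_1I_2\sum_o\iota_o^2\le2d_1d_2+(2g+m)d_2\le4p^{2/3}d_2d .
\]
By Cauchy--Schwarz and \eqref{eqparams}, the square of the left side of \eqref{eqnef} is at most
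\[
(|s|^2+mI_1I_2)\cdot4p^{2/3}d_2d\le ab\,d_2d\le(bd_1+ad_2)^2 .
\]
This proves \eqref{eqnef}. In particular $L_\pm$ is nef, and it is big since $L_\pm^2\ge2ab-|s|^2>0$. By Riemann--Roch for nef divisors, the sections of $nL_+$ of index at least $n$ along $O$ form a space of dimension $(L_+^2-mI_1I_2)n^2/2+o(n^2)$.

\emph{Step 2: small sections vanish along $O$.} At the points of $O$, the height for $\bar L_+$ is at most $bh/m+aB/m-\theta\le-\theta/2$. Let $\sigma$ be a section of $nL_+$ of height at most $\theta n/8$, and suppose that its index at $o$ is less than $n$. Use the parameters of Lemma \ref{lemdisc}. The coefficient of a monomial $z_1^{i_1}z_2^{i_2}$ realising the index is a well-defined nonzero element of the fibre of $nL_+$ at $o$. We bound it by Cauchy's inequality on the bidiscs of radii $r_v$.

At finite places the metric is constant in a suitable frame, by Lemma \ref{lemdisc} and $(\ast)$. At infinite places the weight of $b\bar F_1+a\bar F_2$ varies by $O(a/m)$. In a suitable frame, the weight of $[s]$ is $O(|s|\,|w_1|\,|w_2|)$, where $w_i$ is the Abel--Jacobi vector from the centre of the $i$-th disc. The disc of radius $R_v$ maps to $X$ with multiplicity at most 6, so the mean value inequality gives $|w_i|\ll1/m$. The total variation is therefore $O(a/m)$, which is at most $\theta/8$ if $c_1$ is small.

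Since $i_1\le nI_1$ and $i_2\le nI_2$, the product formula gives
\[
\frac{\theta n}2\le\frac{\theta n}8+\frac{\theta n}8+O\big(nI_1h+nI_2\log p\big).
\]
This is false for large $p$. Hence $\bar L_+$ satisfies $(ii)$ of Lemma \ref{lemsiegel} with $\theta'=\theta/8$ and $V=mI_1I_2$. For $\bar L_-$ we take $V=0$.

Both bundles satisfy $(i)$ with $\mu=0$. Indeed, given a nonzero section, choose roots of unity $\zeta,\zeta'$ such that it has no zero on $j^{-1}(\zeta)\times j^{-1}(\zeta')$. The heights of these points for $\bar L_\pm$ sum to zero, because fibres of $j$ have class zero in $J\otimes\R$. The product formula then gives $(i)$.

\emph{Step 3: conclusion.} Let $\bar M_1$ and $\bar M_2$ be the canonical nef bundles on $Y$ with heights $\la sx',sx'\ra$ and $\la y',y'\ra$ at $(x',y')$. For rational $\eta>0$, the bundle $\frac1{2\eta}\bar M_1+\frac\eta2\bar M_2\mp[s]$ is nef, being a pullback from $J$ by $sx'\mp\eta y'$. So Lemma \ref{lemsiegel} applies to $\bar L_\pm+\frac\eta2\bar M_2$. For $p$ fixed, this perturbation preserves Step 1 and changes the estimates of Step 2 by $O(\eta)$. Letting $\eta\to0$, we get
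\[
\bar L_+^3\le-\tfrac38\,\theta\,mI_1I_2,\qquad\bar L_-^3\le0 .
\]
In the sum, the terms of odd degree in $[s]$ cancel. As $\bar F^2=0$,
\[
\bar L_+^3+\bar L_-^3=6(b\bar F_1+a\bar F_2)\cdot[s]^2 .
\]
By Faltings--Hriljac, the Deligne pairing of $[s]$ with itself over $X_1$ has height at least $-\la sx',sx'\ra$ at $x'$. Its intersection with $\bar F$ is the limit of its mean heights over the fibres $j^N=1$, as $N\to\infty$. Lemma \ref{lemheights} $(b)$ thus gives $\bar F_1\cdot[s]^2\ge-O(p^\eps|s|^2/m)$, and likewise for $\bar F_2$. Therefore $\theta mI_1I_2\ll p^\eps a|s|^2/m$, which is the desired inequality.
\end{proof}

\section{The approximate functional equation and the first moment}\label{secmoment}

We first describe the Galois action on the points to be excluded.

\begin{lem}\label{leminertia}
Let $E$ be an elliptic curve over an unramified extension of $\Q_p$, whose mod $p$ image normalises a nonsplit Cartan subgroup $\F_{p^2}^\times$. Then inertia acts through $\F_{p^2}^\times$, by a character with the same twelfth power as a fundamental character of level 2.
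\end{lem}

\begin{proof}
The image has order prime to $p$, so inertia acts through a cyclic group. The curve becomes semistable after an extension of ramification index $e\in\{1,2,3,4,6\}$. If the reduction were ordinary or multiplicative, some element would have eigenvalues $1$ and $a\in\F_p\setminus\{\pm1\}$, which is impossible in the normaliser. So it is supersingular.

If the Hasse invariant had valuation $i/e$ with $0<i<e$, the Newton polygon would give $p$-torsion points of valuation $i/(ep(p-1))$, hence wild ramification. So all nonzero $p$-torsion points have valuation $1/(p^2-1)$. By \cite[\S1.9]{Se72}, the subgroup of index $e$ of inertia acts by the restrictions of the fundamental characters of level 2 of $\Q_p$. A generator of the image of inertia then has projective order greater than 2, so it lies in the Cartan subgroup.
\end{proof}

Let $E/K$ be as in Theorem \ref{thmmain}, with $p\nmid D$, and let $\varphi$ be its character with values in $\F_{p^2}^\times$. The field $K$ is imaginary, since a complex conjugation cannot lie in $\F_{p^2}^\times$. The prime $p$ is inert, since a Frobenius of $\Q_p$ exchanges the two fundamental characters. Outside $p$, inertia has cyclic image of order dividing 4 or 6, so $\varphi^{12}$ is unramified. By class field theory, for a suitable identification $\F_{p^2}=\Ocal_K/p$,
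\begin{equation}\label{eqphi}
\varphi^{12}((\alpha))=\alpha^{12}\bmod p\qquad(\alpha\in\Ocal_K\text{ prime to }p).
\end{equation}

\emph{For the rest of this section, $K$ has class number one.} Let $C=(\Ocal_K/p)^\times/\F_p^\times\subset G$, which is cyclic of order $p+1$ and exchanges the two components. Let $H=C[12]$, and let $e_C,e_H$ be the averaging projectors.

Let $Q\in X(\Qb)$ be given by a curve with CM by $\Ocal_K$ and an $\Ocal_K$-linear trivialisation of its $p$-torsion. Let $P$ be given by $E$ and an $\F_{p^2}$-linear trivialisation. Then $\Gal(\overline K/K)$ acts on $P$ and on $Q$ through characters with values in $C$. Both curves satisfy \eqref{eqphi}, so \emph{these two characters agree modulo $H$}.

Put $h=h(P)$. Le Fourn's form of the isogeny theorem \cite[Theorem 5.2]{LF1} gives, in the Cartan case and for $[K:\Q]\le2$, the bound $p^2\ll\max(1,h_{\rm Fal}(E))^2$. Hence
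\begin{equation}\label{eqhp}
h\gg p .
\end{equation}

\medskip
\emph{Gross--Zagier and Kolyvagin.} The restriction of $\pi^U$ to $C$ is multiplicity free. We consider the pairs $(\pi,\psi)$ where $\psi$ is a character of $C/H$ occurring in $\pi^U$. Let $P_{\pi,\psi},Q_{\pi,\psi}\in J(\Qb)\otimes\C$ be the corresponding components. We view $\psi$ as a ring class character of $K$, and put $L(s,\pi\times\psi)=L(s,\pi_K\otimes\psi)$.

The characters of $C$ missing from $\pi^U$ are exactly those for which the tame parameter of $\pi\times\psi$ at $p$ has inertia invariants. There are none for a principal series, one for a twist of Steinberg, and two for a supercuspidal. (Twists of unramified representations do not occur, as $S_2(\SL_2(\Z))=0$.) So for our pairs the Euler factor at $p$ is 1, and the conductor is $p^4D^2$. The sign is $-1$ by Tunnell--Saito \cite[Theorem 1.3]{YZZ}.

Apply the Gross--Zagier formula \cite[Theorem 1.2]{YZZ} to the $\psi$-eigenvector of $\pi^U$. It expresses the height of $Q_{\pi,\psi}$ as $L'(1/2,\pi\times\psi)/(\vol(X)L(1,\ad\pi))$, times a constant depending on $K$ and the normalised local toric periods. At finite places other than $p$, the vector is spherical, $\Ocal_K$ is optimally embedded and $\psi$ is unramified. These periods therefore do not depend on $(\pi,\psi)$ (see \cite[\S3]{CST}). At $p$ the torus is compact modulo the centre and the vector is an eigenvector. So the period is $L_p(1,\ad\pi)$ times a factor $\asymp1$ independent of $(\pi,\psi)$. Thus
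\begin{equation}\label{eqGZ}
\la Q_{\pi,\psi},Q_{\pi,\psi}\ra=c_p\,\frac{L'(1/2,\pi\times\psi)}{W_\pi},\qquad c_p\asymp p^{-3},
\end{equation}
with $c_p$ independent of $(\pi,\psi)$.

The points $P_{\pi,\psi}$ and $Q_{\pi,\psi}$ lie in the same eigenspace, for the Hecke field and for a ring class character, of the Mordell--Weil group of the simple abelian variety attached to $\pi$. Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne} says that this eigenspace has dimension one, if $\pi$ has no CM and the component of a CM point in it is nonzero. Therefore
\begin{equation}\label{eqrankone}
|\la P_{\pi,\psi},Q_{\pi,\psi}\ra|^2=\la P_{\pi,\psi},P_{\pi,\psi}\ra\la Q_{\pi,\psi},Q_{\pi,\psi}\ra\qquad(\pi\text{ without CM}).
\end{equation}
This is trivially true when $Q_{\pi,\psi}=0$.

Finally, Michel and Venkatesh \cite[Theorem 1.1]{MV} prove a subconvex bound for $\GL_2$ over a fixed field, uniformly in the analytic conductor. Apply it to $\pi_K\otimes\psi|\cdot|^{it}$. By Phragm\'en--Lindel\"of and Cauchy's formula, there is an absolute $0<\delta<1/20$ such that
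\begin{equation}\label{eqsubconvex}
L'(1/2,\pi\times\psi)\ll p^{1-4\delta}.
\end{equation}

\emph{The moment.} Let $\Lcal$ be the operator acting by $L'(1/2,\pi\times\psi)$ on our eigenlines, and by 0 where $\psi|_H\ne1$. Let $\chi$ be the character of $K$, and $Y_0=p^2|D|/4\pi^2$. The function $Y_0^z\Gamma(1+z)^2L(1/2+z,\pi\times\psi)$ is odd. Integrating it against $dz/z^2$ gives
\begin{equation}\label{eqAFE}
\Lcal=\sum_{(\ga,p)=1}\frac{\omega(N\ga)}{N\ga}\,T_{N\ga}\,\gamma_\ga\, e_H,\qquad\omega(n)=\frac2{2\pi i}\int_{(2)}L^{(p)}(1+2z,\chi)\Gamma(1+z)^2\Big(\frac{Y_0}n\Big)^z\frac{dz}{z^2},
\end{equation}
where $\gamma_\ga\in C$ is the image of a generator of $\ga$. Moving the contour shows that $\omega(n)\ll p^\eps$, and that the terms with $N\ga>p^{2+\eps}$ have total operator norm $O(p^{-100})$.

\begin{prop}\label{propmoment}
Let $u=(T_4-1)(7-T_4)$. Then $\la\Lcal P,P\ra\ll h\log p$ and $-\la u\Lcal P,P\ra\gg h$.
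\end{prop}

\begin{proof}
Let $w\in\{1,u\}$, and let $T$ be $w$ times the sum \eqref{eqAFE} truncated at $p^{2+\eps}$. It is symmetric, it commutes with $C$, and $\|T\|\ll p^{1-4\delta}$. As $C$ exchanges the components, $n_T=\frac12\Tr T$, the trace being taken on $H_1$. By Lemma \ref{lemheights} $(c)$ and \eqref{eqhp},
\begin{equation}\label{eqmom1}
\la w\Lcal P,P\ra=\frac{\Tr T}{2m}\,h-\la D_T,P\ra+O(hp^{-3\delta}).
\end{equation}
Let $T_{r,\gamma}$ be the correspondence $T_r\gamma$, with the diagonal removed when $r$ is a square and $\gamma=1$. By the Hecke relations,
\[
T=\kappa+\sum_{r,\gamma}b(r,\gamma)\,T_{r,\gamma},\qquad r\ll p^{2+\eps},\quad\gamma\in C,\quad b(r,\gamma)\ll p^\eps/r ,
\]
with $\kappa\in\R$. Each $r$ is within a bounded even power of 2 of some $N\ga$, and it occurs with $O(p^\eps)$ elements $\gamma$. Let $\Fix_{r,\gamma}$ be the intersection of $T_{r,\gamma}$ with the diagonal. By \eqref{eqinter},
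\[
\Tr T_{r,\gamma}=O(r^{1+\eps})-\deg\Fix_{r,\gamma},\qquad\la D_T,P\ra=-\sum b(r,\gamma)\la\Fix_{r,\gamma},P\ra .
\]
A noncuspidal point occurs in $\Fix_{r,\gamma}$ once for each pair $\pm\beta$ of endomorphisms of its curve, not in $\Z$, of degree $r$ and acting on the projective level structure as $\gamma^{-1}$.

\emph{The terms $\gamma=1$.} Here $\beta$ is scalar modulo $p$, so $(\Tr\beta)^2\equiv4r\bmod p^2$. This leaves $O(1)$ traces, each with $O(r^{1/2+\eps}/p)$ elliptic curves and $O(p^3)$ level structures. Each of the $p^2-1$ cusps has multiplicity $O(\sum_{r_1r_2=r}\min(r_1,r_2))$. So $\deg\Fix_{r,1}\ll p^2r^{1/2+\eps}$.

These terms come from generators $\alpha$ whose image in $C$ lies in $H$. Such $\alpha$ belong to at most 12 sublattices of index $p$ of $\Ocal_K$, and $\sum1/|\alpha|\ll p^\eps$ over those with $|\alpha|\le p^{1+\eps}$. Hence $\sum_r|b(r,1)|\deg\Fix_{r,1}\ll p^{2+\eps}$. The divisors $\Fix_{r,1}$ are $G$-invariant, so they pair to zero with $P$.

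\emph{The terms $\gamma\ne1$.} No cusp is fixed, because $\gamma$ stabilises no line. The trace of $\beta$ lies in at most two classes modulo $p$. For a given curve, $\beta$ generates its endomorphism ring modulo $p$, so only $O(p)$ level structures occur. Hence $\deg\Fix_{r,\gamma}\ll p^{1+\eps}\sqrt r$.

Let $S=\sum_zn_zz$ be the sum of the $|b(r,\gamma)|\Fix_{r,\gamma}$ over the terms with $\gamma\ne1$ and $b(r,\gamma)$ of a given sign. It is $C$-invariant, and $\deg S\ll p^{2+\eps}$. If $z$ has CM by the order of discriminant $\Delta$, then $|\Delta|\ll p^{2+\eps}$, and
\[
n_z\ll p^\eps\sum_{\beta\notin\Z,\ N\beta\ll p^{2+\eps}}\frac1{N\beta}\ll\frac{p^\eps}{\sqrt{|\Delta|}} .
\]
There are $O(p|\Delta|^{1/2+\eps})$ such $z$. They satisfy $h(z)\ll p^\eps$, by Siegel's lower bound for class numbers. Separating $|\Delta|\le p$ from $|\Delta|>p$ gives $\sum n_z^2\ll p^{3/2+\eps}$. By Lemma \ref{lemheights} $(a)$ and $(b)$,
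\[
\la S,S\ra\ll p^\eps\Big(\sum n_z^2+\frac{(\deg S)^2}m\Big)\ll p^{3/2+\eps}.
\]
The $p+1$ translates of $P$ under $C$ are distinct, so the same lemma gives $\la e_CP,e_CP\ra\ll h/p$. Thus $\la S,P\ra=\la S,e_CP\ra\ll h^{1/2}p^{1/4+\eps}\ll hp^{-1/4+\eps}$.

We have also obtained $\Tr T=4g\kappa+O(p^{2+\eps})$. So \eqref{eqmom1} becomes
\begin{equation}\label{eqmom2}
\la w\Lcal P,P\ra=\frac{2g}m\,\kappa h+O(hp^{-3\delta}).
\end{equation}

\emph{The main term.} An ideal contributes to $\kappa$ only if $N\ga$ is a square and $\gamma_\ga\in H$. Then $\ga=(k\beta^2)$, with $k\in\Z$ and $\beta$ coprime to $\bar\beta$, and $\beta^{24}\equiv\bar\beta^{24}\bmod p$. If $\beta$ is not a unit, this forces $N\beta\gg p^{1/12}$. Such ideals contribute $O(p^{-1/12+\eps})$ in total.

There remain the ideals $(k)$. The diagonal has coefficient 1 in $T_{k^2}$. In $uT_{4^i}=(-T_{16}+6T_4-11)T_{4^i}$ it has coefficient $-6$ for $i=0$, $24$ for $i=1$, and $0$ for $i\ge2$. Therefore
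\[
\kappa=\frac2{|H|}\cdot\frac1{2\pi i}\int_{(2)}Y_0^z\,\Gamma(1+z)^2L^{(p)}(1+2z,\chi)\,Z_w(z)\frac{dz}{z^2}+o(1),
\]
where $Z_1(z)=\zeta^{(p)}(2+2z)$ and $Z_u(z)=6(4^{-z}-1)\zeta^{(2p)}(2+2z)$. Move the contour to $\operatorname{Re}z=-1/4$. For $w=1$ we find $\kappa\ll\log p$. For $w=u$ we find
\[
\kappa=-\frac{12\log4}{|H|}\,L(1,\chi)\,\zeta^{(2)}(2)+o(1).
\]
With \eqref{eqmom2}, this proves the proposition.
\end{proof}

We now convert the moment into a correlation between $P$ and a translate of $Q$. For $\gamma\in C$, define $t_\gamma\in\T$ by
\begin{equation}\label{eqdeft}
(t_\gamma,s)=\la sP,e_H\gamma Q\ra\qquad(s\in\T).
\end{equation}
The weight $W_\pi$ is removed with a short Dirichlet polynomial, in the manner of Kowalski and Michel \cite{KoM}.

\begin{prop}\label{propcorr}
There are $\gamma\in C$ and an effective $v\in\T$, with $\deg v\ll p^{1-\delta+\eps}$ and $\|v\|\ll p^\eps$, such that $t=t_\gamma$ satisfies
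\[
-(t,vt)\gg p^{-\eps}\big(|t|^2+hp^{-4}\big).
\]
The Hecke correspondences occurring in $v$ have degree at most $p^2$.
\end{prop}

\begin{proof}
Put $\Sigma=h/p^3$ and $m_\pi=\sum_\psi\la P_{\pi,\psi},P_{\pi,\psi}\ra\la Q_{\pi,\psi},Q_{\pi,\psi}\ra$. Write $s_\pi$ for the eigenvalue of $s\in\T$ on $\pi^U$. By \eqref{eqGZ}, $\sum_\pi w_\pi W_\pi m_\pi=c_p\la w\Lcal P,P\ra$ for $w\in\T$. So Proposition \ref{propmoment} gives
\begin{equation}\label{eqmass}
\sum_\pi m_\pi\ll p^\eps\Sigma,\qquad-\sum_\pi u_\pi W_\pi m_\pi\gg\Sigma .
\end{equation}
By Lemma \ref{lemheights} $(b)$, \eqref{eqGZ} and \eqref{eqsubconvex}, we also have $m_\pi\ll p^{-1-4\delta+\eps}\Sigma$.

Let $S_R(\pi)=\sum_{(n,2p)=1}\lambda_\pi(n^2)e^{-n/R}/n$. Its limit as $R\to\infty$ is
\[
S_\infty(\pi)=\frac{L^{(2p)}(1,\ad\pi)}{\zeta^{(2p)}(2)}=\frac{(7-T_4)_\pi\,W_\pi}{8\,\zeta^{(2p)}(2)} .
\]
Take $R=p^{1-\delta}$ and $R'=p^{1+\delta}$. The conductor of $\ad\pi$ is at most $p^2$. Mellin inversion and the convexity bound therefore give $S_{R'}-S_\infty\ll p^{-\delta/2+\eps}$.

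For the $\pi$ of conductor $p^2$, the large sieve \cite[Theorem 2]{DI} gives
\[
\sum_\pi\Big|\sum_{n\le N}a_n\lambda_\pi(n)\Big|^2\ll(pN)^\eps(p^2+N)\sum|a_n|^2 .
\]
We apply it with $N=R'^2p^\eps$, and bound trivially the $O(p)$ terms of conductor $p$. This yields $\sum_\pi|S_{R'}-S_R|^2\ll p^\eps R'^2/R=p^{1+3\delta+\eps}$. By Cauchy--Schwarz and the bound on $m_\pi$,
\begin{equation}\label{eqweight}
\sum_\pi|S_R(\pi)-S_\infty(\pi)|\,m_\pi\ll p^{-\delta/2+\eps}\Sigma .
\end{equation}
Define
\[
v=(T_4-1)\sum_{(n,2p)=1,\ n\le R\log^2p}e^{-n/R}\,\frac{T_{n^2}}{n^2}.
\]
It is effective, because $T_4-1$ is the correspondence of cyclic 4-isogenies. Its degrees are as stated, and $\|v\|\ll p^\eps$ by Deligne's bound. By \eqref{eqmass} and \eqref{eqweight}, $-\sum_\pi v_\pi m_\pi\gg\Sigma$.

By \eqref{eqdeft}, $(t_\gamma)_\pi=\la e_\pi P,e_H\gamma Q\ra/2d_\pi$. Parseval's identity on $C$ gives, for $w\in\T$,
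\[
\frac1{|C|}\sum_{\gamma\in C}(t_\gamma,wt_\gamma)=\sum_\pi\frac{w_\pi}{2d_\pi}\sum_\psi|\la P_{\pi,\psi},Q_{\pi,\psi}\ra|^2 .
\]
The inner sum is at most $m_\pi$. By \eqref{eqrankone} it equals $m_\pi$ unless $\pi$ has CM, and the $m_\pi$ of CM forms sum to $O(p^{-1/2}\Sigma)$. As $d_\pi=p+O(1)$, the mean of $-(t_\gamma,vt_\gamma)$ is $\gg hp^{-4}$, while the mean of $|t_\gamma|^2$ is $\ll hp^{-4+\eps}$. Some $\gamma$ therefore has the required property.
\end{proof}

\section{Final computations and proof of Corollary \ref{cormain}}\label{secfinal}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may assume that $p$ is large and does not divide $D$.

\emph{Class number one.} Take $t=t_\gamma$ and $v$ from Proposition \ref{propcorr}. Since $\|v\|\ll p^\eps$,
\begin{equation}\label{eqtlarge}
|t|^2\gg hp^{-4-\eps}.
\end{equation}
Let $T$ be a Hecke correspondence of degree at most $p^6$. The points in $T^\natural e_H\gamma Q$ have CM, so they differ from $P$. They have height $O(\log p)$, by the variation of heights under isogeny. By \eqref{eqdeft}, Lemma \ref{lemheights} $(a)$ and \eqref{eqhp},
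\begin{equation}\label{eqonesided}
(t,T)\le\frac{2h}m\deg T .
\end{equation}
Proposition \ref{propvojta} needs a bound on both sides, so we modify $t$. Put
\[
A=\frac{4h}m(1+\deg v)+3|t| .
\]
Let $s$ be the point nearest to $t$ in the convex polyhedron of $\T$ defined by $(s,T)\ge-A\deg T$, for all Hecke correspondences $T$ of degree at most $m$. Then $s=t+N$, where $N\in\T$ is a nonnegative combination of those $T^\natural$ for which $(s,T)=-A\deg T$. This set of $T$ is stable under conjugation and transposition, so $N$ is effective and supported on it. It follows that
\begin{equation}\label{eqproj}
(s,t)=|s|^2+A\deg N,\qquad|s|\le|t|,\qquad\deg N\le|s||t|/A .
\end{equation}
If $\deg T\le m$ and $T$ does not occur in $N$, then $N\cdot T\ge0$. So $(N,T)\le4\deg N\deg T$ by \eqref{eqinter}, and
\[
(s,T)\le\Big(\frac{2h}m+\frac{4|t|^2}A\Big)\deg T\le A\deg T .
\]
Hence $|(s,T)|\le A\deg T$ for all $T$ of degree at most $m$.

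The negative moment shows that little has been lost. As $vN$ is effective, \eqref{eqonesided} and \eqref{eqproj} give
\[
-(t,vt)=-(s,vt)+(vN,t)\le\|v\|\,|s||t|+\frac{2h}m\deg v\deg N\ll p^\eps|s||t| .
\]
By Proposition \ref{propcorr} and \eqref{eqtlarge},
\begin{equation}\label{eqslarge}
|s|\gg p^{-\eps}|t|,\qquad|s|^2\gg hp^{-4-\eps}.
\end{equation}

By \eqref{eqdeft} and \eqref{eqproj}, some point $y$ of $H\gamma Q$ satisfies $\theta:=\la sP,y\ra\ge|s|^2$. The curve $E$ has no CM, and $j(y)$ takes one of nine values. So Proposition \ref{propvojta} applies to $(P,y)$. Since $A\ll hp^{-2-\delta+\eps}+p^\eps|s|$, it gives
\[
p^6|s|^4\ll p^\eps h\big(hp^{-2-\delta}+p^{1/3}|s|+hp^{-7/3}\big).
\]
If the middle term dominates, then $|s|^3\ll hp^{-17/3+\eps}$. With \eqref{eqslarge} this gives $h\ll p^{2/3+\eps}$, against \eqref{eqhp}. Otherwise $|s|^4\ll h^2p^{-8-\delta+\eps}$, against \eqref{eqslarge}. Thus $p$ is bounded.

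\emph{Class number greater than one.} We adapt an argument of Momose \cite{Mo}. By Linnik's theorem for ray classes \cite{We}, there are split primes $\gq_1,\gq_2$ of $K$, of distinct norms $q_1,q_2\le|D|^{O(1)}$, such that $\gq_1$ is not principal and $\gq_1\gq_2=(\alpha)$. Suppose $p>(2q_1q_2)^{48}$.

Potentially multiplicative reduction at $\gq_i$ would give an element of the Cartan subgroup with eigenvalues $\pm(1,q_i)$, forcing $q_i\equiv1\bmod p$. So the reduction is potentially good. Then $\varphi^{12}(\gq_i)\equiv\beta_i^{12}$ modulo a fixed prime above $p$, where $\beta_i$ is an imaginary quadratic integer of norm $q_i$. By \eqref{eqphi}, $p$ divides the norm of $(\beta_1\beta_2)^{12}-\alpha^{12}$, which has absolute value at most $(2(q_1q_2)^6)^8<p$. Hence $(\beta_1\beta_2)^{12}=\alpha^{12}$.

Comparing valuations above $q_1$, we see that $\beta_1$ generates the extension of $\gq_1$ to $K(\beta_1)$. If $\beta_1\notin K$, the automorphism fixing $\beta_1$ and conjugating $K$ would fix $\gq_1$, which is split. If $\beta_1\in K$, then $\gq_1$ is principal. Both are impossible, so $p\le|D|^{O(1)}$.
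\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]\hspace*{\fill}

$(a)$ Suppose that $p$ is large and $\rho_{E,p}$ is not surjective. By \cite{Ma,Se81,BP}, the image normalises a nonsplit Cartan subgroup. Because of complex conjugation it is not contained in that subgroup, whose preimage therefore defines a quadratic field $K$. This field is unramified at $p$ by Lemma \ref{leminertia}. At any other prime of semistable reduction, inertia is unipotent and hence acts trivially. So $|D|\le4N_{\rm add}$, and we apply Theorem \ref{thmmain} to $E$ over $K$.

$(b)$ For large $p$, $\rho_{E,p}$ is irreducible by \cite{Ma}, and it becomes abelian over the CM field of the newform. It is thus not surjective, and we are in the situation of $(a)$. The projective image is dihedral, with cyclic part of order at least $(p+1)/12$ by Lemma \ref{leminertia}. This cyclic part is its only abelian subgroup of index at most 2. So $K$ is the CM field, and Theorem \ref{thmmain} applies.

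$(c)$ The CM field $K$ of $E_0$ has $|D|\le163$. By $(b)$, $E$ has CM once $p$ is large. The projective image of $\rho_{E_0,p}$ is dihedral, with cyclic part of order at least $(p-1)/12$, as one sees on inertia at $p$. As in $(b)$, the CM field of $E$ is therefore $K$.

The Hecke characters $\psi_E,\psi_0$ of the two curves then differ by a character with values in $\Ocal_K^\times$. Modulo a prime above $p$, $\psi_E$ is congruent to $\psi_0$ or to $\bar\psi_0$. In the second case the cyclic part would have order at most 6. So $\psi_E/\psi_0$ is trivial modulo that prime, hence trivial. The two curves have the same $L$-function, and they are isogenous over $\Q$ by Faltings' theorem.
\end{proof}

\end{document}
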